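\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Online Machine Minimization on Unrelated Machines\\ without Speed Augmentation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In {\em online machine minimization}, jobs with hard deadlines arrive over time and must be scheduled, with preemption and migration, on few machines. We study the problem on unrelated machines. There are $m$ machine types, each job has an arbitrary processing time on each type, and the algorithm may switch on extra machines but may not speed any machine up. We show that the optimal competitive ratio is $\Theta(\log\log m)$. If $\mu$ machines of each type suffice offline, then our deterministic algorithm meets every deadline with $O(\mu\log\log m)$ machines of each type. No algorithm, even a randomized one, does better by more than a constant factor. The ratio does not depend on $\mu$, on the number of jobs, or on the processing times. To our knowledge, no bound depending only on $m$ was known, even for restricted assignment.

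Like earlier algorithms for mixed packing and covering, ours is driven by an exponential potential function. We shift the logarithmic loss of this method from the loads of the machines to the waiting times of the jobs, where a maximal inequality reduces it to its own logarithm. The main new difficulty is that a job can make up for a delay by visiting a faster machine. We handle this by letting jobs wait on credit, and by simulating a second schedule that decides which jobs should save up for the end of their windows.
\end{abstract}

\section{Introduction}

A data center that saves energy by keeping machines off must decide, as work comes in, how many machines of each kind to switch on. Azar and Panigrahi~\cite{AP12} studied this decision in the machine activation model of Khuller, Li, and Saha~\cite{KLS10}, where the machines are unrelated and all jobs share one time horizon. Their online algorithm may overshoot the horizon by a factor of $O(\log m)$, which is unavoidable when assignments are irrevocable. In the application, however, every job has its own time window, deadlines often cannot be stretched, and the remedy for overload is to start more machines. This raises the following question: {\em how many extra machines does a heterogeneous system need in order to meet all deadlines online?}

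Formally, there are $m$ machine {\em types}. Job $j$ has an integer release date $r_j$, an integer deadline $d_j$, and a processing time $p_{ij}\in(0,\infty]$ on type $i$, all revealed at time $r_j$. Running $j$ for time $t$ on a machine of type $i$ completes a fraction $t/p_{ij}$ of it. Jobs may be preempted and migrated. A machine runs one job at a time, and a job runs on one machine at a time. Every job must be completed within its {\em window} $I_j=[r_j,d_j)$. Let $\mu$ be the least integer such that this is possible offline with $\mu$ machines of each type. An online algorithm is {\em $c$-competitive} if it always meets all deadlines with at most $c\mu$ machines of each type.

Extra machines are a much weaker resource than extra speed. A machine of speed $c$ can simulate $c$ machines, but no number of machines can return lost time to a job. On identical machines ($m=1$), speed $2$ suffices for the earliest-deadline-first rule~\cite{PSTW02}, whereas the best published bound for extra machines, after two decades of work, is $O(\log\log\mu)$~\cite{IMPS17}.

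\paragraph{Our Contributions.}
We determine the competitive ratio up to a constant factor. (For $m\le 4$, read $\log\log m$ as $1$.)

\begin{theorem}\label{thm:main}
There is a deterministic $O(\log\log m)$-competitive algorithm for online machine minimization with $m$ unrelated machine types.
\end{theorem}

In particular, if the jobs fit on a given fleet of $m$ unrelated machines, then $O(\log\log m)$ copies of each machine suffice online. Whatever the startup costs are, the algorithm pays $O(\log\log m)$ times the cost of that fleet. This factor is exponentially smaller than the $\Theta(\log m)$ of irrevocable load balancing~\cite{AAFPW97,ANR95}. At the other extreme, the case $m=1$ gives a constant ratio for identical machines, as asked by Phillips, Stein, Torng, and Wein~\cite{PSTW02}. The dependence on $m$ is optimal.

\begin{theorem}\label{thm:lower}
Every algorithm, deterministic or randomized, has competitive ratio at least $(\frac12-o(1))\log_2\log_2 m$. This holds even if $\mu=1$, all jobs have the same deadline, and each job can run on only two types.
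\end{theorem}

Our results concern competitive ratios only. The algorithm is not polynomial-time, and its constants are large. We also do not address the online choice of which types to buy when their startup costs differ.

\paragraph{Our Techniques.}
Exponential potential functions~\cite{AAFPW97,AP12} satisfy packing constraints online up to a logarithmic factor. We enforce machine capacities exactly at every moment, and apply the potential to the time that jobs spend waiting. To absorb the loss, we compete against an offline schedule in which jobs wait a factor $1/\epsilon$ less than in the optimum. Such a schedule needs only $O(\log(1/\epsilon))$ times as many machines (Section~\ref{sec:offline}). For identical machines, this principle is due to Chen, Megow, and Schewior~\cite{CMS18}, and was refined in~\cite{AC18,IMPS17}. Three obstacles remain.
\begin{itemize}
\item The loss of the potential method grows with the number of jobs. We remove this dependence by restarting the potential wherever prices become high, and by showing that restarts are rare (Section~\ref{sec:packing}).
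\item A job may have so little slack that even rare events are fatal. We protect such jobs by a rule based on parametric supermodular maximization (Section~\ref{sec:guard}).
\item On unrelated machines a job has no fixed laxity, since the optimum can create laxity by running it briefly on a fast machine. We let a job fall behind if it simultaneously reserves fast machine time at the end of its window (Section~\ref{sec:credit}). Close to the deadline it is too late for this. We therefore cut the end of the window into $O(\log\log m)$ phases, and {\em rehearse} each phase on a simulated system. A job that falls behind in the rehearsal saves up enough to sit out the phase. For any other job, the rehearsal itself shows that there is room to run it (Section~\ref{sec:main}).
\end{itemize}

\paragraph{Previous Work.}
For identical machines, Phillips {\em et al.}~\cite{PSTW02} proved a lower bound of $5/4$ and an upper bound logarithmic in the ratio of job sizes. Chen {\em et al.}~\cite{CMS18} obtained $O(\log\mu)$, and $O(1)$ for laminar or agreeable windows. Azar and Cohen~\cite{AC18} improved this to $O(\log\mu/\log\log\mu)$, and Im, Moseley, Pruhs, and Stein~\cite{IMPS17} to $O(\log\log\mu)$. We borrow the idea of scanning jobs by decreasing release date from~\cite{CMS18}, and the use of doubly exponential scales from~\cite{IMPS17}. For unit jobs the optimal ratio is $e$~\cite{DMPY14}, and without migration no ratio depending only on $\mu$ is possible~\cite{CMS16}. A recent preprint~\cite{Wake26} relates the problem to online energy minimization with wake-up costs.

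For unrelated machines, the results of~\cite{AP12} were extended to mixed packing and covering in~\cite{ABFP13}. Tasks of known duration can be balanced with a loss logarithmic in $m$ and in the ratio of durations~\cite{AKPPW97}. Karakostas and Kolliopoulos~\cite{KK26} bound the number of machine copies needed to remove migration offline. The maximal inequality, shifted grids and stopping-time argument used below are standard tools of harmonic analysis (see e.g.~\cite{Stein93}).

\section{Preliminaries}

By adding types on which no job can run, we assume that $m$ exceeds a large absolute constant. We write $L=\ln m$ and $x^+=\max(x,0)$. We also assume that $\mu$ is known, at the cost of a factor $4$~\cite{CMS18}: whenever the optimum of the released jobs exceeds our guess, we double the guess and send all later jobs to fresh machines. Finally, we cut each unit of time into $2^N$ {\em slots}, where $N$ depends only on $m$ and is so large that all intervals named below consist of whole slots. From now on, time is measured in slots.

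\paragraph{Schedules.}
We add a type $0$, of unlimited capacity, that stands for idling. An {\em allocation} is a probability vector $x=(x_0,\dots,x_m)$, which gives the fraction of a slot that a job spends on each type. A {\em schedule} gives each job $j$ an allocation $x_j(t)$ in each slot $t\in I_j$. Its {\em load} is $\max_{i\ge1,t}\frac1\mu\sum_j x_{ij}(t)$, and we use the same word for any family of nonnegative vectors. A schedule of load at most $c$ can be carried out on $\lceil c\rceil\mu$ machines of each type, because a fractional bipartite matching is a convex combination of integral ones (cf.~\cite{LL78}). We fix an optimal schedule $x^*$, which has load at most $1$.

The {\em rate} of job $j$ on type $i$ is $v_{ij}=|I_j|/p_{ij}$, with $v_{0j}=0$. Its {\em gain} is $w_{ij}=v_{ij}-1$, and its {\em deficit} is $\delta_{ij}=(-w_{ij})^+\le1$. We extend these linearly to allocations. A job finishes on time if and only if its total gain over $I_j$ is nonnegative. Let $v_j=\max_i v_{ij}\ge1$ and $\sigma_j=v_j-1$, and fix a {\em fastest type} attaining $v_j$. Job $j$ is {\em light} if $v_j\ge m$, and {\em heavy} otherwise. Its {\em weight} is $\omega_j=1/(\mu v_j)$. Since $j$ needs machine time at least $|I_j|/v_j$, every interval $D$ satisfies
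\begin{equation}\label{eq:volume}
\sum_{j:\,I_j\subseteq D}\omega_j|I_j|\le m|D|
\qquad\text{and}\qquad
\sum_{j\text{ heavy}:\,I_j\subseteq D}|I_j|\le\mu m^2|D|.
\end{equation}

The {\em endowment} of a heavy job is $\beta_j=\sigma_j|I_j|/m^3$. Let $\tau_{ij}$ be the time that $x^*$ runs $j$ on type $i$ if $w_{ij}>0$, and $0$ otherwise, plus $|I_j|/m^3$ if $i$ is the fastest type. Put $S_j=\sum_i\tau_{ij}w_{ij}\ge\beta_j$. The total deficit of $j$ in $x^*$ is at most $\min(S_j,\sigma_j|I_j|)$, and by Eqn.~\ref{eq:volume},
\begin{equation}\label{eq:tau}
\sum_i\tau_{ij}\le2|I_j|
\qquad\text{and}\qquad
\sum_{j\text{ heavy}:\,I_j\subseteq D}\tau_{ij}\le2\mu|D|.
\end{equation}

For $0\le g<1$, let $N_j(g)=\{i\ge1:\delta_{ij}\le g\}$, which is nonempty. The {\em ladder from $g_0>0$ to $C$} consists of the numbers $g_0,2g_0,4g_0,\dots$ that are smaller than $\min(1,C)$. Summing a geometric series gives
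\begin{equation}\label{eq:ladder}
(\min(\delta_{ij},C)-g_0)^+\le\sum_{g\text{ in the ladder}}g\cdot{\bf 1}[i\notin N_j(g)].
\end{equation}

\paragraph{Homes.}
For $\alpha\in\{0,1\}$, the {\em cells} of order $k\ge0$ in grid $\alpha$ are the intervals of length $4^k$ whose endpoints are congruent to $\alpha(4^k-1)/3$ modulo $4^k$. The cells of each grid form a $4$-ary tree. For $k\ge1$, the order-$k$ endpoints of the two grids are at least $4^{k-1}$ apart. Hence, if $4^{k-2}<|I_j|\le4^{k-1}$, then $I_j$ lies in an order-$k$ cell of some grid. We fix such a cell $D_j$ and call it the {\em home} of $j$. Note that $4|I_j|\le|D_j|<16|I_j|$.

The grid and the parity of $k$ divide the jobs into four {\em classes}. Within a class, $j'$ is {\em junior} to $j$, and $j$ is {\em senior} to $j'$, if $D_{j'}\subsetneq D_j$, or if $D_{j'}=D_j$ and $j'$ arrives after $j$. This is a total order on the jobs of the class whose homes contain a given slot.

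Suppose that jobs of one class request load on a type. The {\em priority rule} grants the request of $j$ in a slot if the requests of $j$ and its juniors in that slot total at most $1$. The granted load is at most $1$, as one sees from the most senior granted job. In any set of slots, the number of times that $j$ is denied is at most the total load that $j$ and its juniors request in those slots.

\section{The Offline Comparators}\label{sec:offline}

In this section, we construct the offline schedules that our algorithm competes against. Let $T$ be a finite set of slots and let $1/\lambda$ be a positive integer. The {\em dilation} $T^\lambda$ is the union of all intervals $J$ with $|T\cap J|\ge\lambda|J|$.

\begin{lemma}\label{lma:dilation}
We have $|T^\lambda|\le2|T|/\lambda$. If $T$ lies in an interval $I$, then $|T^\lambda\cap I|\ge\min(|I|,|T|/\lambda)$.
\end{lemma}
\begin{proof}
A minimal family of such intervals $J$ covering $T^\lambda$ covers each slot at most twice, which gives the first claim. For the second, suppose that $I\not\subseteq T^\lambda$. Every maximal run $C$ of $T^\lambda\cap I$ has a neighbor outside $T^\lambda$, so $|T\cap C|<\lambda(|C|+1)$. By integrality, $|T\cap C|/\lambda\le|C|$. Now sum over the runs.
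\end{proof}

\noindent
Consequently, if a schedule $y$ runs job $j$ on a set $N$ of types for all but $\nu$ time in $I_j$, then for $T\subseteq I_j$,
\begin{equation}\label{eq:support}
2\nu\le|T|/\lambda\le|I_j|
\quad\Longrightarrow\quad
\sum_{t\in T^\lambda}\sum_{i\in N}y_{ij}(t)\ge\frac{|T|}{2\lambda}.
\end{equation}

The next lemma converts such estimates into a schedule. Each {\em client} $q$ has a width $b_q$, a set of slots $A_q$, and finitely many {\em demands} $(N,a)$, where $a\ge0$ and the nonempty sets $N\subseteq\{1,\dots,m\}$ form a chain. We are also given a nonnegative {\em reference} $y_{iq}(t)$ and a finite set $\Lambda$ of reciprocals of integers. A demand $(N,a)$ of $q$ is {\em supported} if, for every $T\subseteq A_q$ with $|T|>a$, some $\lambda\in\Lambda$ satisfies $\sum_{t\in T^\lambda}\sum_{i\in N}y_{iq}(t)\ge b_q|T|/(2\lambda)$.

\begin{lemma}\label{lma:demands}
Suppose that the reference has load at most $Y$ and all demands are supported. Then there are $z_{iq}(t)\ge0$ of load at most $4Y|\Lambda|$ such that $\sum_{i\ge1}z_{iq}(t)\le b_q$, and every demand $(N,a)$ of $q$ satisfies $\sum_{t\in A_q}(b_q-\sum_{i\in N}z_{iq}(t))\le b_qa$.
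\end{lemma}
\begin{proof}
By the minimax theorem, it suffices to meet the demands, for any prices $f_i(t)\ge0$, at total price at most $4\mu Y|\Lambda|\sum_{i,t}f_i(t)$. Let $\pi_N(t)=\min_{i\in N}f_i(t)$. We waive each demand $(N,a)$ in the $\lfloor a\rfloor$ slots of $A_q$ where $\pi_N$ is largest. In each slot, client $q$ places $b_q$ on the cheapest type of its smallest set $N$ that is not waived, if there is one. This meets all demands.

Fix $\theta>0$. Let $E$ be the set of slots in which $q$ pays a unit price above $\theta$, and let $T_N=\{t\in A_q:\pi_N(t)>\theta\}$. A demand $(N,a)$ that is used in a slot of $E$ has $|T_N|>a$. For the smallest such $N$ we have $E\subseteq T_N$. Moreover, $T_N\subseteq F_i:=\{t:f_i(t)>\theta\}$ for all $i\in N$. Since this demand is supported,
\[
b_q|E|\le2\sum_{\lambda\in\Lambda}\lambda\sum_i\sum_{t\in F_i^\lambda}y_{iq}(t).
\]
By Lemma~\ref{lma:dilation}, the sum of the right-hand side over all $q$ is at most $4\mu Y|\Lambda|\sum_i|F_i|$. Integrating over $\theta$ completes the proof.
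\end{proof}

\begin{lemma}\label{lma:offline}
Let $0<\epsilon\le1/2$.
\begin{enumerate}
\item[(a)] If $y\ge0$ has load at most $Y$ and $\sum_{t\in I_j}y_{ij}(t)\ge b_{ij}|I_j|$ for all $j$ and $i\ge1$, then there are $z_{ij}(t)\in[0,b_{ij}]$ of load $O(Y\log(1/\epsilon))$ with $\sum_{t\in I_j}(b_{ij}-z_{ij}(t))\le\epsilon b_{ij}|I_j|$.
\item[(b)] Suppose that each job $j$ has a chain of sets $N$ of real types, and spends time at most $\nu_{jN}\le|I_j|/4$ outside $N$ in $x^*$. Then there is a schedule of load $O(\log(1/\epsilon))$ in which $j$ spends time at most $\epsilon\nu_{jN}$ outside $N$.
\item[(c)] If in (b) all $\nu_{jN}\le\epsilon|I_j|/4$ and $1/\epsilon$ is an integer, then load $8$ suffices.
\end{enumerate}
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lma:demands}. In (a) and (b), let $\Lambda$ consist of the powers of $1/2$ in $[\epsilon/4,1]$. For (a), each pair $(j,i)$ is a client with width $b_{ij}$, reference $y_{ij}$, and demand $(\{i\},\epsilon|I_j|)$. Given $T$, choose $\lambda$ with $|I_j|\le|T|/\lambda<2|I_j|$. Then $T^\lambda\supseteq I_j$, so the demand is supported.

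For (b) and (c), each job is a client with width $1$, reference $x^*$, and demands $(N,\epsilon\nu)$, where $\nu=\nu_{jN}$. If $|T|\ge2\nu$, use Eqn.~\ref{eq:support} with $\lambda=1$. Otherwise, use it in (b) with the $\lambda$ for which $2\nu\le|T|/\lambda<4\nu$, and in (c) with $\lambda=\epsilon/2$. In (c) we have $|\Lambda|=2$.
\end{proof}

\section{The Online Packing Procedure}\label{sec:packing}

We now give a general procedure that tracks an offline schedule with a loss independent of the number of jobs. Its parameters are a load bound $c$ and a power of four $\Gamma\ge16m(m+2)$. Let $K=6\ln\Gamma$.

The procedure is applied to a subset of the jobs. Job $j$ {\em opens} at the first time at or after $r_j$ that is an endpoint of a cell of length $|D_j|/\Gamma$ in its grid. It stays open until the end of $D_j$, and it owns at most $m+2$ {\em accounts}. In each slot, every open job is shown a compact convex set of {\em actions}. An action determines an allocation, linearly. It also makes nonnegative {\em charges}, convex and continuous in the action, to accounts of the job and of its open seniors. After its deadline, a job idles and charges nothing.

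A {\em comparator} is an offline choice of actions that has load at most $c$, and that charges each account of each job $j$ at most $1/2$ in total and at most $\Gamma/|D_j|$ in any one slot.

\subsection{The Algorithm}

The four classes are treated separately. Every cell receives a {\em level}, and a job and its accounts have the level of the job's home. For an account $R$ of job $j$, write $D_R=D_j$ and $\omega_R=\omega_j$. Let $u_R$ be the total charged to $R$ so far by jobs {\em of the same level}. The {\em price} of $R$ is $\omega_Re^{u_R}$, and its {\em potential} is $\Phi_R=\omega_R|D_R|e^{u_R}$.
\begin{itemize}
\item {\bf Level step.} All sufficiently long cells have level $0$. Suppose that the parent of a cell $D$ has level $b$. At the start of $D$, add up the prices of the open level-$b$ accounts whose homes strictly contain $D$. If the sum exceeds $2\Gamma^2$, then $D$ gets level $b+1$. Otherwise, it gets level $b$.
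\item {\bf Action step.} In each slot and for each level, choose actions for the open jobs of that level so as to minimize the resulting total potential of the level, subject to load at most $c$. A job has {\em failed} from the first slot in which this takes one of its accounts to $u_R>K$. Failed jobs continue to take part in this step.
\item {\bf Execution step.} Let $b(t)$ be the level of the current slot $t$, which is a cell of length $1$. Levels below $b(t)-1$ are {\em suspended}. A job that is neither suspended nor failed executes its action. A failed job requests a fraction $\min(1,m/v_j)$ of the slot on its fastest type, in every remaining slot of its window. If the priority rule grants the request, the job is {\em rescued}.
\end{itemize}
A slot of $I_j$ is {\em lost} if $j$ neither executes its action nor is rescued in it. The job idles in lost slots.

\subsection{Analysis}

\begin{lemma}\label{lma:packing}
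If a comparator exists, then the procedure has load at most $8c+4$, and each job $j$ loses at most $48|I_j|/\Gamma$ slots.
\end{lemma}
\begin{proof}
In each class, two levels execute and rescues add load $1$. This gives the load bound. Now fix a class. By Eqn.~\ref{eq:volume}, every cell $D$ satisfies
\begin{equation}\label{eq:carleson}
\sum_{R:\,D_R\subseteq D}\omega_R|D_R|\le\Gamma|D|.
\end{equation}

\noindent{\bf Potential inside a cell.}
Fix a cell $D$ of level $b$, and consider only jobs and accounts of level $b$. In any slot, the comparator's actions for these jobs are feasible in the action step. Let $u_R^*$ be their charges and $\Delta u_R$ ours, and let $\Phi_R$ denote the potential after the slot. First-order optimality and the convexity of the charges give $\sum_R\Phi_R\Delta u_R\le\sum_R\Phi_Ru_R^*$. By the convexity of the exponential, the left-hand side bounds the increase of the total potential in the slot.

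Let $\Phi_R^0$ be the potential of $R$ at the start of $D$, or at its opening if that is later. Let $\Delta_R$ be its increase during $D$, and let $U_R\le1/2$ be the comparator's charge to $R$ during $D$. Summing over the slots of $D$ gives $\sum_R\Delta_R\le\sum_R(\Phi_R^0+\Delta_R)U_R$, and hence $\sum_R\Delta_R\le2\sum_R\Phi_R^0U_R$. Three kinds of accounts contribute to the right-hand side.
\begin{enumerate}
\item Accounts with $D_R\subseteq D$ contribute at most $\Gamma|D|$, by Eqn.~\ref{eq:carleson}.
\item Accounts with $D_R\supsetneq D$ that are open at the start of $D$ have total price at most $2\Gamma^2$, by the level step. They also have $U_R\le\Gamma|D|/|D_R|$. So they contribute at most $4\Gamma^3|D|$.
\item An account with $D_R\supsetneq D$ that opens in the interior of $D$ has $|D_R|/\Gamma<|D|$. Its home therefore lies in the ancestor of $D$ of length $\Gamma|D|$. By Eqn.~\ref{eq:carleson}, these accounts contribute at most $\Gamma^2|D|$.
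\end{enumerate}
Thus the level-$b$ accounts with homes in $D$ have final potential at most $(2\Gamma+\Gamma^2+4\Gamma^3)|D|$. Call $D$ a {\em root} if its parent has a lower level. For a root only the first kind occurs, and the bound improves to $2\Gamma|D|$.

\smallskip\noindent{\bf Deep levels are rare.}
Let $D$ be a root of level $b$. The roots $D'\subseteq D$ of level $b+1$ are disjoint. Each of them lies in the homes of level-$b$ accounts whose final prices sum to more than $2\Gamma^2$, and these homes lie in $D$. Multiplying by $|D'|$ and summing gives $2\Gamma^2\sum|D'|\le2\Gamma|D|$, that is, $\sum|D'|\le|D|/\Gamma$. A job $j$ of level $b$ is suspended only inside roots of level $b+2$. These lie in disjoint roots of level $b+1$ inside $D_j$. So $j$ is suspended for at most $|D_j|/\Gamma$ slots.

\smallskip\noindent{\bf Failures are rare.}
By the previous paragraph, the roots strictly inside any cell $D$ have total length at most $2|D|$. Hence the accounts of all levels with homes in $D$ have final potential at most $(6\Gamma+\Gamma^2+4\Gamma^3)|D|\le\Gamma^4|D|$. A failed job has an account with $e^{u_R}>\Gamma^6$. So the failed jobs with homes in $D$ satisfy $\sum\omega_j|D_j|\le|D|/\Gamma^2$. A failed job requests load at most $m\omega_j$. Therefore the priority rule denies $j$ at most $m|D_j|/\Gamma^2\le|D_j|/\Gamma$ times.

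Finally, $j$ loses at most $|D_j|/\Gamma$ slots before it opens. The total is at most $3|D_j|/\Gamma\le48|I_j|/\Gamma$.
\end{proof}

\section{The Guard Schedule}\label{sec:guard}

Let $W=4m^7$, and define the {\em excess} of an allocation over $g$ as $e_j^g(x)=\sum_ix_i(\delta_{ij}-g)^+$. The purpose of this section is to make deficits above $W\sigma_j$ negligible.

\begin{lemma}\label{lma:guard}
There is an online schedule $x'$ of the heavy jobs, of load $O(1)$, with $\sum_te_j^{W\sigma_j}(x_j'(t))\le\beta_j/2$ for every $j$.
\end{lemma}

\noindent
We first solve a one-dimensional problem, in which time is treated as continuous.

\begin{lemma}\label{lma:admission}
Let $c$ be a positive integer. Suppose that jobs arrive with allowances $a_j\ge0$ such that $\sum_j(|T\cap I_j|-a_j)^+\le c|T|$ for every set $T$ of slots. Then an online rule can admit at most $2c$ jobs at any moment, while refusing each job $j$ for at most $2a_j$ time in $I_j$.
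\end{lemma}
\begin{proof}
At time $t$, number the released jobs $1,\dots,n$ in order of arrival, and put $r_0=r_1$. For a set $G$ of jobs, let $n_G(s)$ count the members whose windows contain $s$. For $0\le j\le n$ and integers $h\ge0$, define
\[
F_j(t,h)=\max_{G\subseteq\{j+1,\dots,n\}}\Psi(G,h),
\qquad
\Psi(G,h)=\int_{r_j}^t(n_G(s)+h-c)^+\,ds-\sum_{q\in G}a_q.
\]
This function is nonnegative, convex in $h$, and continuous, piecewise linear and nondecreasing in $t$. The hypothesis, applied to $T=\{s:n_G(s)>c\}$, gives $F_j(t,0)=0$. Moving the lower limit of the integral earlier does not change the maximizers. For $h\le h'$, convexity gives
\[
\Psi(G\cup G',h')+\Psi(G\cap G',h)\ge\Psi(G,h)+\Psi(G',h').
\]
As usual~\cite{Topkis78}, it follows that there is a largest maximizer $G_j(h)$, and that it grows as $h$ increases or $j$ decreases. Let $y_j(h)=h+n_{G_j(h)}(t)$. Then $y_j$ is increasing, and $y_{j-1}\ge y_j$.

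The rule is as follows. For a job $j$ with $t\in I_j$, let $\theta$ be the smallest minimizer in
\[
P_j(t)=\min_{0\le h\le2c}\bigl(F_j(t,h)-ha_j\bigr).
\]
Admit $j$ if $y_j(\theta)<2c$, and refuse it otherwise. This decision is piecewise constant in $t$.

The function $P_j$ is nondecreasing, and it takes values in $[-2ca_j,0]$. At all but finitely many times its derivative is that of the active branch, namely $(y_j(\theta)-c)^+$. This is at least $c$ whenever $j$ is refused. So $j$ is refused for at most $2a_j$ time.

To count the admitted jobs, let $k_j=|\{h\ge0:y_j(h)<2c\}|$. Then $k_n=2c$ and $k_{j-1}\le k_j$. Suppose that $j$ is admitted, and put $h=k_j-1$, so that $h\ge\theta$. Since $\theta<2c$ is a minimizer and $F_j$ is convex, $F_j(t,h+1)-a_j\ge F_j(t,h)$. The window of $j$ covers $[r_j,t]$, so adding $j$ to a set $G$ has the effect of raising $h$ by one and subtracting $a_j$. Hence $G_j(h+1)\cup\{j\}$ is a maximizer for $F_{j-1}(t,h)$. Thus $y_{j-1}(h)\ge y_j(k_j)\ge2c$, which gives $k_{j-1}\le k_j-1$. Since $k_0\ge0$, at most $2c$ jobs are admitted.
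\end{proof}

\subsection{The Algorithm}

To {\em patch} an allocation $x$ above $g$ by an allocation $x'$ means to keep the mass of $x$ on types of deficit at most $g$, and to redistribute the rest in proportion to $x'$. The load of a patched schedule is at most the sum of the two loads. Let $W'=4\cdot3^m$.

\paragraph{Deficits above $W'\sigma_j$.}
For a set $U$ of real types, let $g_j(U)=\min_{i\notin U}\delta_{ij}$, where the minimum includes type $0$. For each nonempty $U$, we run the rule of Lemma~\ref{lma:admission} on the heavy jobs with $g_j(U)>W'\sigma_j$, using
\[
c=8\mu|U|\qquad\text{and}\qquad a_j=3^{-m}\sigma_j|I_j|/g_j(U).
\]
At any moment, let $\theta_j$ be the maximum of $W'\sigma_j$ and of $g_j(U)$ over all $U$ that currently refuse $j$. We assign each job to a type of deficit at most $\theta_j$, possibly type $0$, with at most $16\mu$ jobs on each real type. Averaging over each slot gives a schedule $x''$. No job arrives inside a slot, so this can be computed at the start of the slot.

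\paragraph{Deficits between $W\sigma_j$ and $W'\sigma_j$.}
Let $\psi_j(x)=\sum_ix_i(\min(\delta_{ij},W'\sigma_j)-W\sigma_j)^+$. We run the packing procedure on the heavy jobs with $\sigma_j>0$, using $\Gamma=4^m$ and $c=8$. An action is an allocation $x$, and it charges $\psi_j(x)m^3/(4\beta_j)$ to the job's only account. The schedule $x'$ is the result, patched above $W'\sigma_j$ by $x''$. For jobs with $\sigma_j=0$, we set $x'=x''$.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lma:guard}]
We begin with $x''$. In $x^*$, a job that takes part in the rule for $U$ spends time at most $\sigma_j|I_j|/g_j(U)\le3^{-m}|I_j|/4$ outside $U$. By Lemma~\ref{lma:offline}(c), some schedule of load $8$ reduces this time to $a_j$. That schedule runs $j$ on $U$ for at least $|T\cap I_j|-a_j$ time during $T$. This proves the hypothesis of Lemma~\ref{lma:admission}.

Suppose that all types of deficit at most $\theta_j$ lie in $U$. Then $g_j(U)>\theta_j$, so $j$ takes part in the rule for $U$ and is admitted by it. There are at most $16\mu|U|$ such jobs, and none if $U$ is empty. By Hall's theorem, the assignment exists. The deficit of $j$ exceeds $W'\sigma_j$ only while some $U$ refuses $j$, and it is then at most $g_j(U)$ for one such $U$. Therefore
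\[
\sum_te_j^{W'\sigma_j}(x_j''(t))\le\sum_U2a_jg_j(U)\le2^{m+1}3^{-m}\sigma_j|I_j|\le\beta_j/4.
\]

Next, we find a comparator for the packing procedure. The ladder from $W\sigma_j$ to $W'\sigma_j$ has at most $2m$ values $g$. In $x^*$, job $j$ spends time at most $\sigma_j|I_j|/g\le m^{-7}|I_j|/4$ outside $N_j(g)$. Lemma~\ref{lma:offline}(c) with $\epsilon=m^{-7}$ and Eqn.~\ref{eq:ladder} give a schedule of load $8$ in which $\psi_j$ totals at most $2m^{-6}\sigma_j|I_j|=2\beta_j/m^3$. Its total charge is at most $1/2$. Its charge per slot is at most $W'm^6/(4|I_j|)\le\Gamma/|D_j|$. So it is a comparator.

In our run, the slots in which $j$ executes its action contribute at most $4K\beta_j/m^3=O(\beta_j/m^2)$ to the total of $\psi_j$. Rescued slots contribute nothing. By Lemma~\ref{lma:packing}, lost slots contribute at most $48\cdot4^{-m}W'\sigma_j|I_j|$. So the total is at most $\beta_j/4$. Finally, if $x$ is patched above $W'\sigma_j$ by $x''$, the result has excess at most $\psi_j(x)+e_j^{W'\sigma_j}(x'')$ over $W\sigma_j$. Adding the two bounds proves the lemma.
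\end{proof}

\section{The Credit Procedure}\label{sec:credit}

This section concerns heavy jobs with $\sigma_j>0$. Fix $\eta\in[m^{-24},1/4]$, and let $\kappa=\eta/L^3$. The {\em repayment interval} $J_j$ consists of the last $\eta|I_j|$ slots of $I_j$. Each job also has a {\em service interval} $A_j\subseteq I_j\setminus J_j$ and a continuous convex {\em debt function} $\varphi_j$ on allocations. This function takes values in $[0,W\sigma_j]$, vanishes on the fastest type, and is revealed by the start of $A_j$.

\begin{lemma}\label{lma:credit}
Suppose that some schedule $z$ of load at most $c$ has $\sum_{t\in A_j}\varphi_j(z_j(t))\le\kappa S_j$ for all $j$. Then we can choose, online,
\begin{itemize}
\item allocations $x_j(t)$ for $t\in A_j$, of load at most $8c+4$, and
\item {\em repayments} $\rho_j(t)\ge0$ for $t\in J_j$, of load at most $12$, which use only types of positive gain and have $\sum_i\rho_{ij}(t)\le1/L$,
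\end{itemize}
such that $\sum_{t\in J_j}\sum_i\rho_{ij}(t)w_{ij}\ge\sum_{t\in A_j}\varphi_j(x_j(t))-\beta_j/m$ for all $j$.
\end{lemma}

\subsection{The Algorithm}

Let $\Gamma_0$ be the smallest power of four that is at least $m^{60}$. We run the packing procedure with $\Gamma=\Gamma_0$, so that $K=O(L)$. Outside $A_j$, the only action of $j$ is to idle. In a slot of $A_j$, an action consists of an allocation $x$, a {\em write-off} $s\in[0,W\sigma_j]$, and {\em purchases} $a_i\ge0$ of time on types of positive gain, such that
\[
\sum_ia_i\le2Wm^3\qquad\text{and}\qquad\varphi_j(x)\le s+\sum_ia_iw_{ij}.
\]
Each job owns a write-off account, a time account, and one account for each real type. An action of $j$ charges
\begin{itemize}
\item $sm^2/\beta_j$ to the write-off account of $j$;
\item $\sum_ia_i/(4\kappa|I_j|)$ to the time account of $j$;
\item $a_i/(4\kappa\mu|D_q|)$ to the type-$i$ account of $q$, for $q=j$ and for every open senior $q$ of $j$.
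\end{itemize}
The allocations $x_j(t)$ for $t\in A_j$ are those of the execution step.

Let $o_{ij}$ be the total time on type $i$ purchased by $j$ before it fails. In every slot of $J_j$ before it fails, $j$ requests a fraction $2o_{ij}/|J_j|$ of the slot on each type $i$. The priority rule is applied separately to each class and level. Granted requests become repayments unless the level is suspended. In a slot of $J_j$ in which $j$ is rescued, its repayment is a fraction $1/L$ of the slot on its fastest type.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lma:credit}]
We first construct a comparator. Call slot $t$ {\em crowded} for $j$ if more than $\mu m^{15}$ heavy jobs $q$ of its class have $t\in D_q\subseteq D_j$. By Eqn.~\ref{eq:volume}, at most $256|I_j|/m^{13}$ slots are crowded for $j$. In any slot $t$, there are at most $\mu m^{15}$ open jobs of a class for which $t$ is not crowded, as one sees from the one with the largest home.

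The comparator uses the allocation $z_j(t)$. Write $\varphi=\varphi_j(z_j(t))$. If $t$ is crowded for $j$, it writes off $\varphi$. Otherwise, it purchases $a_i=\varphi\tau_{ij}/S_j$, which is allowed by Eqn.~\ref{eq:tau} since $S_j\ge\beta_j$. The write-offs of $j$ total at most $256W\sigma_j|I_j|/m^{13}\le\beta_j/(2m^2)$. Its purchases on type $i$ total at most $\kappa\tau_{ij}$. By Eqn.~\ref{eq:tau}, every account is therefore charged at most $1/2$. Since $1/\kappa\le m^{25}$, the charge per slot to any account of $q$ is $O(m^{50})/|D_q|$. For the type accounts, this uses the bound $\mu m^{15}$ on the number of purchasers. So we have a comparator, and Lemma~\ref{lma:packing} applies.

The repayments have load at most $3$ per class, coming from two levels and the rescues. The time account gives $\sum_i2o_{ij}/|J_j|\le8K\kappa/\eta\le1/L$. The write-offs of $j$ before failure total at most $K\beta_j/m^2$. Rescued slots create no debt, and lost slots create debt at most $48W\sigma_j|I_j|/\Gamma_0\le\beta_j/m^2$. Hence
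\[
\sum_{t\in A_j}\varphi_j(x_j(t))\le\sum_io_{ij}w_{ij}+\beta_j/m.
\]

It remains to show that the purchases are delivered. Consider a junior $q$ of $j$, of the same level, that makes a request in a slot of $J_j$ before $j$ fails. We claim that $q$ opened no earlier than $j$. This is clear if $D_q=D_j$. Otherwise, the two jobs are in the same class, so $|I_q|\le|D_j|/64<|I_j|/4$. As $I_q$ meets the last quarter of $I_j$, it starts after the midpoint of $I_j$, and the claim follows.

All purchases of such jobs $q$, and of $j$ itself, were thus charged to the accounts of $j$ before $j$ failed. On each type they total at most $4K\kappa\mu|D_j|$. So the request of $j$ on type $i$ is denied at most $8K\kappa|D_j|\le|J_j|/4$ times. Also, at most $|J_j|/4$ slots are lost. For each $i$, therefore, at least half of the slots of $J_j$ either deliver $2o_{ij}/|J_j|$ on type $i$ or rescue $j$. A rescued slot has gain $\sigma_j/L\ge\sum_i(2o_{ij}/|J_j|)w_{ij}$, which covers all types at once. So the repayments have total gain at least $\sum_io_{ij}w_{ij}$.
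\end{proof}

\section{The Scheduling Algorithm}\label{sec:main}

We now combine the pieces. Each procedure below has its own machines, so their loads add up. A job that completes early simply leaves its later allocations unused.

\subsection{The Algorithm}

\paragraph{Light Jobs.}
We run the packing procedure with $\Gamma=\Gamma_0$ and a suitable $c=O(\log\log m)$. An action is an allocation $x$, and it charges $2K(1-\frac14\sum_ix_iv_{ij})^+/|I_j|$ to the job's only account.

\paragraph{Heavy Jobs.}
A job with $\sigma_j=0$ follows the guard schedule. For the other jobs, define the {\em clipped} deficit $\hat\delta_{ij}=\min(\delta_{ij},W\sigma_j)$ and gain $\hat w_{ij}=\max(w_{ij},-W\sigma_j)$, extended linearly to allocations.

Let $\xi_0$ be the largest power of $1/2$ that is at most $L^{-5}$, and let $\xi_{k+1}=\xi_k^2$. We cut each window into a body, some phases, and a remainder. The {\em body} ends $\xi_0^4|I_j|$ slots before the deadline. There is a {\em phase} for each of the $O(\log\log m)$ indices $k\ge0$ with $\xi_k>m^{-3}$. It runs from $\xi_k^4|I_j|$ to $\xi_k^8|I_j|$ slots before the deadline. The {\em remainder} has at most $m^{-12}|I_j|$ slots. We run the following copies of the credit procedure, where $\xi=\xi_k$.
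\begin{itemize}
\item {\bf Body.} The service interval is the body. We use $\eta=\xi_0^4$, $\varphi_j(x)=(-\hat w_j(x))^+$, and a suitable $c=O(\log\log m)$.
\item {\bf Rehearsal $k$.} We use $\eta=\xi/4$, $A_j=I_j\setminus J_j$, $\varphi_j(x)=\xi^2\hat\delta_j(x)$, and $c=1$. The allocations are only simulated, but the repayments are real. Let $V_j$ be the total clipped deficit of the simulated allocations of $j$, and put
\[
g_j=\frac{V_j}{\xi^2|I_j|}+\frac{\sigma_j}{m^4}.
\]
This number is known before phase $k$ of job $j$ begins.
\item {\bf Phase $k$.} The service interval is the phase. We use $\eta=\xi^8$, $\varphi_j(x)=\sum_ix_i(\hat\delta_{ij}-g_j)^+$, and a suitable $c=O(1)$.
\end{itemize}
In addition, $j$ requests a fraction $2/m^3$ of every slot of $I_j$ on its fastest type. The priority rule decides these {\em endowment requests}.

In slot $t$, let $x_j(t)$ be the allocation given by the body or the current phase. In the remainder, let it be idle. We patch $x_j(t)$ above $W\sigma_j$ by the guard allocation $x_j'(t)$. The repayments and the granted endowment request of $j$ take up a fraction $\alpha=O(\log\log m)/L\le1$ of the slot. The job receives these, together with $1-\alpha$ times the patched allocation.

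\subsection{Analysis}

\begin{lemma}\label{lma:light}
All light jobs finish on time.
\end{lemma}
\begin{proof}
For each light job we define a reference $y_j(t)$ and a vector $b_j$ such that
\[
\sum_ib_{ij}\le1,\qquad\sum_ib_{ij}v_{ij}=4,\qquad\sum_ty_{ij}(t)\ge b_{ij}|I_j|.
\]
Suppose first that types of rate at least $4$ do at least half of the work of $j$ in $x^*$. Let $y_j$ be $8x_j^*$ restricted to these types, and let $b_j$ be its time average, scaled down to rate $4$. Otherwise, $x^*$ runs $j$ for at least $|I_j|/8$ time. We then put $y_{ij}(t)=\frac{32}{m}\sum_{i'\ge1}x^*_{i'j}(t)$ and $b_{ij}=4/v_j$ on the fastest type $i$, and zero elsewhere. The load of $y$ is at most $8+32$.

Lemma~\ref{lma:offline}(a) with $\epsilon=1/(4K)$ now gives a comparator of load $O(\log K)=O(\log\log m)$. In our run, the shortfall $(1-\frac14\sum_ix_iv_{ij})^+$ totals at most $|I_j|/2$ over the slots in which $j$ executes its action. A rescued slot has rate $m\ge4$, and at most $|I_j|/4$ slots are lost. So the rates of $j$ sum to at least $|I_j|$.
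\end{proof}

Next, we check the hypothesis of Lemma~\ref{lma:credit} for each copy of the credit procedure. For a rehearsal we take $z=x^*$, whose debt is at most $\xi^2S_j\le\kappa S_j$. The next two lemmas deal with the body and the phases.

\begin{lemma}\label{lma:body}
The hypothesis of Lemma~\ref{lma:credit} holds for the body with $c=O(\log\log m)$.
\end{lemma}
\begin{proof}
Let $\epsilon=\xi_0^5$. Let $\bar x_j$ be the average of $x_j^*$ over $I_j$, so that $\hat w_j(\bar x_j)\ge0$. Lemma~\ref{lma:offline}(a) gives $z'_{ij}(t)\le\bar x_{ij}$ for $i\ge1$, which drops at most an $\epsilon$ fraction of each coordinate over time.

Let $g_0=4S_j/|I_j|$. The ladder from $g_0$ to $W\sigma_j$ has $O(L)$ values $g$, since $S_j\ge\beta_j$. In $x^*$, job $j$ spends time at most $S_j/g\le|I_j|/4$ outside $N_j(g)$. Lemma~\ref{lma:offline}(b) and Eqn.~\ref{eq:ladder} give a schedule $z''$ with
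\[
\sum_t\sum_iz''_{ij}(t)(\hat\delta_{ij}-g_0)^+=O(L)\,\epsilon S_j.
\]

Let $z_j(t)$ be obtained from $\bar x_j$ by removing the dropped mass $\gamma(t)=\sum_{i\ge1}(\bar x_{ij}-z'_{ij}(t))$ and redistributing it in proportion to $z''_j(t)$. The load of $z$ is $O(\log(1/\epsilon))=O(\log\log m)$, and
\[
(-\hat w_j(z_j(t)))^+\le\sum_{i\ge1}(\bar x_{ij}-z'_{ij}(t))w_{ij}^++\gamma(t)g_0+\sum_iz''_{ij}(t)(\hat\delta_{ij}-g_0)^+.
\]
Summed over $t$, the three terms are at most $\epsilon S_j$, $4\epsilon S_j$ and $O(L)\epsilon S_j$. Since $\xi_0\le L^{-5}$, the total is at most $\xi_0^4S_j/L^3=\kappa S_j$.
\end{proof}

\begin{lemma}\label{lma:phase}
The hypothesis of Lemma~\ref{lma:credit} holds for each phase with $c=O(1)$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lma:demands} with $\Lambda=\{\xi^4,\xi^5,\dots,\xi^{10}\}$. The reference is the sum of $x^*$ and the simulated allocations of rehearsal $k$, and it has load at most $13$. Job $j$ is a client of width $1$ whose slots are those of its phase. It has the demand $(N_j(g),\xi^9S_j/g)$ for each of the $O(L)$ values $g$ in the ladder from $g_j$ to $W\sigma_j$.

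To see that such a demand is supported, let $T$ be a subset of the phase with $|T|>\xi^9S_j/g$. There are two cases.
\begin{itemize}
\item {\bf Case 1}: $|T|<\xi^{10}|I_j|$. Take $\lambda=\xi^{10}$. Then $2S_j/g\le|T|/\lambda\le|I_j|$. In $x^*$, job $j$ spends time at most $S_j/g$ outside $N_j(g)$. So Eqn.~\ref{eq:support} applies to $x^*$.
\item {\bf Case 2}: $|T|\ge\xi^{10}|I_j|$. Since $|T|\le\xi^4|I_j|$, some $\lambda\in\Lambda$ has $\xi|I_j|\le|T|/\lambda\le|I_j|$. During its service interval, the rehearsal keeps $j$ outside $N_j(g)$ for time at most $V_j/g\le\xi^2|I_j|$. Only $\xi|I_j|/4$ slots follow that interval. The two amounts total at most $\xi|I_j|/2$, so Eqn.~\ref{eq:support} applies to the rehearsal.
\end{itemize}
We obtain a schedule of load at most $4\cdot13\cdot7$. By Eqn.~\ref{eq:ladder}, the debt of $j$ in it is $O(L)\xi^9S_j\le\xi^8S_j/L^3=\kappa S_j$.
\end{proof}

\begin{lemma}\label{lma:heavy}
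All heavy jobs finish on time.
\end{lemma}
\begin{proof}
If $\sigma_j=0$, then $j$ has no deficit in the guard schedule, by Lemma~\ref{lma:guard}. So suppose that $\sigma_j>0$. The patched allocation has gain at least $\hat w_j(x_j(t))-e_j^{W\sigma_j}(x_j'(t))$. Hence, after scaling by $1-\alpha$, it loses at most
\[
(-\hat w_j(x_j(t)))^++e_j^{W\sigma_j}(x_j'(t))
\]
in slot $t$. By Lemma~\ref{lma:guard}, the second term totals at most $\beta_j/2$. We bound the first term on each part of the window, using Lemma~\ref{lma:credit}.
\begin{itemize}
\item On the body, it is the debt. The repayments cover this up to $\beta_j/m$.
\item On phase $k$, it totals at most the debt of the phase plus $g_j\xi^4|I_j|\le\xi^2V_j+\beta_j/m$. Note that $\xi^2V_j$ is the debt of rehearsal $k$. So the repayments of the phase and its rehearsal cover the total up to $3\beta_j/m$.
\item On the remainder, it totals at most $m^{-12}W\sigma_j|I_j|\le\beta_j/m$.
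\end{itemize}
The uncovered loss is thus at most $\beta_j/2+O(\log\log m)\beta_j/m\le\beta_j$.

By Eqn.~\ref{eq:volume}, the endowment request of $j$ is denied at most $(2/m^3)m^2|D_j|\le|I_j|/2$ times. The granted requests therefore gain at least $\sigma_j|I_j|/m^3=\beta_j$. So the total gain of $j$ is nonnegative.
\end{proof}

\noindent
The light jobs and the body each use load $O(\log\log m)$. The guard schedule, the endowment requests, and each of the $O(\log\log m)$ rehearsals and phases use load $O(1)$. Together with Lemmas~\ref{lma:light} and~\ref{lma:heavy}, this proves Theorem~\ref{thm:main}.

\section{The Lower Bound}

\subsection{The Instance}

Fix $h\ge1$. Let $n_h=4h^2$, and let $n_k=2n_{k+1}^2$ for $k<h$. There is a set $M_1$ of $n_1$ {\em slow} types, and there are $h$ {\em fast} types $f_1,\dots,f_h$. For $k<h$, let $M_{k+1}$ be a uniformly random subset of $M_k$ of size $n_{k+1}$.

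All jobs have deadline $n_1$. Round $k$ starts at time $n_1-n_k$, and lasts until the next round starts or, for $k=h$, until the deadline. At its start, a job $(k,i)$ is released for each $i\in M_k$. This job has processing time $n_k$ on type $i$, $n_k/2$ on type $f_k$, and $\infty$ elsewhere.

\subsection{Analysis}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
One machine of each type suffices offline. For $k<h$, the jobs $(k,i)$ with $i\in M_{k+1}$ take turns on $f_k$ during round $k$, for $n_{k+1}$ time each. This fits, since $n_{k+1}^2\le n_k-n_{k+1}$. Each of them spends the rest of round $k$ on its slow machine, and so finishes exactly when the round ends. Every other job runs on its slow machine until the deadline, and no later job needs that machine.

Now consider an algorithm that always meets the deadline with $c\le h$ machines of each type. Choose $i^*$ uniformly from $M_h$. Given the history up to the end of round $l$, the type $i^*$ is uniform in $M_l$. In round $l$, the machines of type $f_k$ provide at most $cn_l$ time. So job $(k,i^*)$ gets expected time at most $c$ on them in that round. Its total time $X_k$ on $f_k$ therefore has expectation at most $ch\le h^2$.

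Let $Y_k$ be the time that this job spends on type $i^*$ in the last round. Since the job finishes, $n_k\le(n_k-n_h)+Y_k+2X_k$. Hence $\mathbb{E}[Y_k]\ge n_h-2h^2=n_h/2$. On the other hand, $\sum_kY_k\le cn_h$. It follows that $c\ge h/2$.

The instance has $n_1+h$ types, where $2n_1=(8h^2)^{2^{h-1}}$. With $m$ types available, we can therefore take $h=(1-o(1))\log_2\log_2m$.
\end{proof}

\end{document}
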